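\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\heading}[1]{\medskip\noindent{\bf #1 }\nopagebreak}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\GLp}{GL^+(2,\bR)}
\newcommand{\Zar}{\mathrm{Zar}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\spn}{span}

\title{Triply ruled submanifolds of Teichm\"uller space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

\heading{Main results.} Write $\cT_{g,n}$ for the Teichm\"uller space of genus $g$ surfaces with $n$ marked points, and $\cM_{g,n}$ for the moduli space. Each nonzero quadratic differential generates a Teichm\"uller disk in $\cT_{g,n}$. A complex submanifold is totally geodesic if every pair of its points is joined by a Teichm\"uller disk inside it. Wright proved that totally geodesic submanifolds of dimension at least 2 project to closed algebraic subvarieties of $\cM_{g,n}$, and that only finitely many subvarieties arise in this way \cite{Wr}.

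A totally geodesic submanifold contains a Teichm\"uller disk in every tangent direction. We show that, whatever the dimension, three directions suffice for both of Wright's conclusions, and that in general two do not.

Our submanifolds are connected but need not be closed. Call a complex submanifold $N\subset\cT_{g,n}$ \emph{$k$-ruled} if, for all $X$ in a subset of $N$ of positive measure, $N$ contains the germs at $X$ of at least $k$ distinct Teichm\"uller disks. For $k=1,2,3$ we say ruled, doubly ruled and triply ruled. An irreducible analytic subvariety of $\cT_{g,n}$ is $k$-ruled if its smooth locus is. An irreducible subvariety of $\cM_{g,n}$ is $k$-ruled if an irreducible component of its preimage is. Let $N^{\Zar}$ be the Zariski closure of the image of $N$ in $\cM_{g,n}$, and call $N$ \emph{algebraic} if $\dim N^{\Zar}=\dim N$.

\begin{thm}\label{T:main}
Every triply ruled complex submanifold of $\cT_{g,n}$ is algebraic. Every closed, irreducible, triply ruled analytic subvariety of $\cT_{g,n}$ projects onto a closed algebraic subvariety of $\cM_{g,n}$.
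\end{thm}

\begin{thm}\label{T:finite}
For each $g$ and $n$, the number of triply ruled subvarieties of $\cM_{g,n}$ is finite.
\end{thm}

To see what happens with two disks, let $g\geq2$ and fix a $g$ dimensional subspace $U$ of the complex cohomology of the reference surface, defined over $\bR$. The condition $H^{1,0}(X)\cap U\neq0$ is the vanishing of a single determinant, and it is equivalent to the same condition for the symplectic complement $U^\perp$. The hypersurface it defines is therefore ruled twice, by the Abelian differentials in $U$ and by those in $U^\perp$. The same construction applies to $\GLp$ invariant linear families of Prym forms. We call the resulting loci \emph{determinantal hypersurfaces}; the precise definition is in Section \ref{S:two}. They account for every failure of algebraicity.

\begin{thm}\label{T:two}
\begin{enumerate}
\item If $N$ is doubly ruled and not algebraic, then $\dim N^{\Zar}=\dim N+1$, and a nonempty open subset of $N$ is a determinantal hypersurface. Conversely, every component of a determinantal hypersurface is doubly ruled.
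\item Doubly ruled submanifolds that are not algebraic exist if and only if $3g-3+n\geq3$ and $(g,n)\neq(1,3)$. In each of these cases $\cT_{g,n}$ contains a closed doubly ruled hypersurface with dense image in $\cM_{g,n}$.
\end{enumerate}
\end{thm}

One can also weaken Wright's hypothesis by keeping all directions but using only one point.

\begin{thm}\label{T:cone}
Let $N\subset\cT_{g,n}$ be a closed irreducible analytic subvariety of dimension at least 2 that is a union of Teichm\"uller disks through a single point. Then $N$ contains the Teichm\"uller disk through any two of its points, and its image in $\cM_{g,n}$ is a closed algebraic subvariety.
\end{thm}

\heading{Context.} Primitive totally geodesic surfaces were constructed in \cite{MMW,EMMW}. The structure of totally geodesic subvarieties has been studied in \cite{AHW,BDR,HLZZ,Jia}, and Apisa and Jia have recently classified them \cite{AJ}.

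Triply ruled subvarieties form a strictly larger class, which we do not attempt to classify. For example, when $g\geq3$, the hyperelliptic curves with an arbitrary marked point form a subvariety of $\cM_{g,1}$ containing the disk generated by each Abelian differential on these curves. It is not totally geodesic, since otherwise its pairwise disjoint lifts would all contain the axis of any point-pushing pseudo-Anosov map.

In genus 2, the determinantal hypersurfaces include the Hilbert modular surfaces, whose ruling by eigenforms was discovered by McMullen \cite{Mc}. Our examples extend his mechanism. There are infinitely many Hilbert modular surfaces in $\cM_2$, so Theorem \ref{T:finite} also fails for two disks. One may compare the classical facts that a triply ruled surface in projective space is a plane, while quadrics are doubly ruled.

\heading{Elements of the proofs.} Let $\pi$ be the projection $(X,q)\mapsto X$. A \emph{ruling} of $N$ is a connected real analytic submanifold $L$ of a stratum of quadratic differentials over $\cT_{g,n}$ that is locally $\GLp$ invariant, and on which $\pi$ restricts to a submersion $L\to N$. The action of $\GLp$ is not holomorphic, so $L$ is not a priori a complex manifold. The first step overcomes this.

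\begin{thm}\label{T:linear}
Let $N$ be a complex submanifold of dimension $d$ that is not algebraic. In period coordinates, every ruling of $N$ is locally an open subset of a complex subspace of dimension $d+1$ defined over $\bR$.
\end{thm}

As in \cite{Wr}, we move tangent spaces by the stabilizer of the tautological plane, in a group computed by Filip and by Eskin-Filip-Wright \cite{Fi2,EFW}. We justify this by applying the Ax-Schanuel theorem for periods \cite{BT,BCFN} to a single Teichm\"uller disk. For earlier uses of functional transcendence in strata, see \cite{KL,BT}, and also \cite{BU}, where it gives finiteness results for orbit closures.

For Theorem \ref{T:main} we apply Ax-Schanuel again, now to a pair of rulings. Their coexistence is an unlikely intersection unless the two linear spaces are symplectic complements in a common variation of Hodge structure. One ruling then determines any other, which leaves no room for a third. A closer look at this situation gives Theorem \ref{T:two}. Because Theorem \ref{T:main} is local, Theorem \ref{T:finite} follows from it by o-minimality.

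\section{Proof of Theorem \ref{T:linear}}

Our statements are unaffected by passing to a finite cover, so from now on $\cM_{g,n}$ denotes the fine moduli space with level 3 structure. Small subsets of $\cT_{g,n}$, and of the strata over it, are identified with their images. Dimensions are complex unless we say otherwise.

Let $Q(X)=T_X^*\cT_{g,n}$ be the space of quadratic differentials on $X$ with at most simple poles at the marked points. We stratify nonzero differentials by their orders at the zeros and marked points, and by whether they are squares. Each $(X,q)$ has a canonical double cover $Y$, possibly disconnected, on which $q$ is the square of an anti-invariant Abelian differential $\omega$. Let $\Sigma\subset Y$ be the preimage of the zeros and marked points. The class of $\omega$ in the anti-invariant cohomology $H^1(Y,\Sigma,\bC)^-$, which we also denote $\omega$, gives period coordinates on the stratum. In these coordinates $\GLp$ acts by the maps
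$$v\mapsto\alpha v+\beta\bar v,\qquad|\alpha|>|\beta|.$$
We write $p$ for the projection to absolute cohomology and $\langle\cdot,\cdot\rangle$ for the complex bilinear intersection form.

The following collects what we need about orbit closures. The references concern Abelian differentials. They apply here by passing to $(Y,\omega)$, and then to a further branched cover on which the marked points become zeros.

\begin{thm}\label{T:orbit}
Let $\cA$ be a $\GLp$ orbit closure in a stratum over $\cM_{g,n}$.
\begin{enumerate}
\item $\cA$ is an irreducible algebraic variety, and is locally a finite union of subspaces defined over $\bR$. There are only countably many such $\cA$ \cite{EM,EMM,Fi1}.
\item Let $T$ be the tangent space to a local branch of $\cA$ at $q$. Then $H=p(T)$ is symplectic, and $F_q=H\cap H^{1,0}(Y)$ is Lagrangian in $H$ \cite{AEM,Fi1}. The number $r=\frac12\dim H$ is the rank of $\cA$.
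\item Let $R=T\cap\ker p$. Over the smooth locus of $\cA$, the identity component of the Zariski closure of the monodromy on $T$ is
$$G(T)=Sp(H)\ltimes\Hom(H,R),$$
the group of automorphisms that are trivial on $R$ and symplectic on $H$ \cite{Fi2}, \cite[Proposition 4.7]{EFW}.
\end{enumerate}
\end{thm}

Set $K_q=T\cap\ker D\pi_q$, and note that $\omega\in K_q$. Let $\cA^\circ$ be the Zariski open set of smooth points of $\cA$ where $\pi|_{\cA}$ has its maximal rank, which is $\dim\overline{\pi(\cA)}$.

The next two lemmas are standard; for the first, compare \cite{KW}.

\begin{lem}\label{L:derivative}
Let $v$ be tangent to a stratum at $(X,q)$.
\begin{enumerate}
\item $\langle p\omega,pv\rangle=c\,q(D\pi(v))$ for a universal constant $c\neq0$.
\item If $v\neq0$ and $D\pi(v)=0$, then $pv$ is a nonzero element of $H^{1,0}(Y)$.
\end{enumerate}
In particular $p$ embeds $K_q$ in $F_q$, so $\dim K_q\leq r$ and $K_q\cap\overline{K_q}=0$.
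\end{lem}

\begin{proof}
Represent $v$ by an anti-invariant closed form vanishing near $\Sigma$. The flat structure $\omega+tv$ has Beltrami coefficient $tv^{0,1}/\omega+O(t^2)$. The pairing of $v^{0,1}/\omega$ with $\omega^2$ is a constant multiple of $\int\omega\wedge v$, which gives (1).

In (2), $v$ is a vertical tangent vector to the cotangent bundle of $\cT_{g,n}$, so it is given by a nonzero $\phi\in Q(X)$. Since $v$ is tangent to the stratum, $\phi$ has order at least $k-1$ at an unmarked zero of $q$ of order $k$, and order at least that of $q$ at each marked point. Hence $\phi/\omega$ is holomorphic on $Y$. Differentiating the periods of $\sqrt q$ shows that $pv$ is the class of $\phi/2\omega$.
\end{proof}

\begin{lem}\label{L:norm}
Let $E\subset T_X\cT_{g,n}$ be a complex subspace. On the set of $q\in Q(X)$ whose Teichm\"uller disks are tangent to $E$, restriction to $E$ is injective and preserves norms.
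\end{lem}

\begin{proof}
Such a $q$ attains its norm on the unit vector $\bar q/|q|\in E$. If $q$ and $q'$ have the same restriction, it follows that $\int q'\bar q/|q|=\|q\|=\|q'\|$. The meromorphic function $q'/q$ is then nonnegative, hence constant, hence 1.
\end{proof}

We now state the Ax-Schanuel theorem. Let $S$ be a smooth irreducible variety, and let $\cV$ be the algebraic flat bundle of an admissible, graded polarizable, integral variation of mixed Hodge structure on $S$. Fix $s_0\in S$, and let $G\subset GL(\cV_{s_0})$ be the Zariski closure of the monodromy. Let $P$ be the set of pairs $(s,\gamma\circ\tau)$, where $\gamma\in G$ and $\tau:\cV_s\to\cV_{s_0}$ is a parallel transport. Over a simply connected neighbourhood of $s_0$, parallel transport defines a section $\sigma$ of $P$.

\begin{thm}[Bakker-Tsimerman]\label{T:AS}
$P$ is an algebraic principal $G$-bundle over $S$. If $\Lambda$ is a connected complex submanifold of the domain of $\sigma$ that is Zariski dense in $S$, then the Zariski closure of $\sigma(\Lambda)$ has dimension at least $\dim\Lambda+\dim G$.
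\end{thm}

This is \cite[Lemma 2.7 and Theorem 1.3]{BT}. The exceptional case of that theorem places $\Lambda$ in a proper subvariety of $S$, which we have excluded. We will use the bundle with fibers $H^1(Y,\Sigma,\bC)^-$, or a sum of two such bundles. The tautological section $\omega$ is algebraic, and hence so is the embedding $v\mapsto\nabla_v\omega$ of the tangent bundle of $\cA^\circ$ into this bundle.

The following proposition says that along a Teichm\"uller disk, the kernel of $D\pi$ is in general position relative to any subspace carried by the group action. Note that a point with dense orbit in $\cA$ is a smooth point, since the singular locus is closed and invariant.

\begin{prop}\label{P:transverse}
Let $q_0=\omega_0^2$ have orbit closure $\cA$, and identify a neighbourhood of $q_0$ in $\cA$ with an open subset of $T$. Let $E\subset T$ be a real subspace containing $\Pi=\spn_\bC(\omega_0,\bar\omega_0)$, and let $J_h$ be the complex span of $hE$. For all $h$ in a dense open subset of a neighbourhood of the identity in $\GLp$, we have $hq_0\in\cA^\circ$ and
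$$J_h\cap K_{hq_0}=\bC\,h\omega_0\qquad\text{or}\qquad J_h+K_{hq_0}=T.$$
\end{prop}

\begin{proof}
Take $S$ to be the smooth locus of $\cA$, with base point $q_0$, and define an algebraic map
$$e:P\to T,\qquad e(q,f)=f(\omega).$$
On each local flat section of $P$ this map is a system of period coordinates, so $e$ is a submersion. Thus $e^{-1}(\Pi)$ has pure dimension $\dim G+2$.

A small ball $\Lambda$ about $\omega_0$ in $\Pi$ is an open piece of the orbit of $q_0$. By analytic continuation along the orbit, it is Zariski dense in $S$. The Zariski closure $W$ of $\sigma(\Lambda)$ is irreducible and lies in $e^{-1}(\Pi)$, so by Theorem \ref{T:AS} it is a component of $e^{-1}(\Pi)$. Therefore $W$ is invariant under the identity component $G_\Pi$ of the subgroup of $G$ that fixes $\Pi$ pointwise.

For nonzero $x=\alpha\omega_0+\beta\bar\omega_0\in\Pi$, set
$$J(x)=\spn_\bC\{\alpha v+\beta\bar v:v\in E\}.$$
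Then $\Pi\subset J(x)$ and $J(h\omega_0)=J_h$, and the spanning vectors depend linearly on $x$. Let $W'$ be the set of $(q,f)\in W$ for which $q\in\cA^\circ$ and $\dim J(e(q,f))$ is maximal. It is nonempty, Zariski open and $G_\Pi$ invariant. On $W'$ the condition
\begin{equation}\label{E:general}
J(x)\cap f(K_q)=\bC x\quad\text{or}\quad J(x)+f(K_q)=T,\qquad x=e(q,f),
\end{equation}
is Zariski open. It suffices to find one point where it holds, for then it holds at $\sigma(x)$ for all $x\in\Lambda$ outside a proper analytic subset.

Choose $x\in\Lambda$ with $\sigma(x)\in W'$, and let $K$ be the kernel of $D\pi$ on $T$ at this point. Since $\Pi=\spn_\bC(x,\bar x)$, Lemma \ref{L:derivative} gives $K\cap(\Pi+R)=\bC x$. If $K=\bC x$ we are done. Otherwise $r\geq2$. Let $K',J',R'$ be the images of $K,J(x),R$ in $T/\Pi$, so $K'\cap R'=0$. By Theorem \ref{T:orbit}, $G_\Pi$ acts on $T/\Pi$ through the full group
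$$Sp(p(\Pi)^\perp)\ltimes\Hom(p(\Pi)^\perp,R).$$
This group is transitive on the complement of $R'$, which contains $K'\setminus0$. By Kleiman's transversality theorem \cite{Kl}, for general $\gamma\in G_\Pi$ the set $\gamma(K'\setminus0)\cap J'$ is either empty or of dimension $\dim K'+\dim J'-\dim T/\Pi$. That is, either $\gamma K'\cap J'=0$ or $\gamma K'+J'=T/\Pi$. Hence \eqref{E:general} holds at $\gamma\sigma(x)$.
\end{proof}

For a complex submanifold $N$, let $QN$ be the set of $(X,q)$ with $X\in N$ and $q\neq0$ such that the germ at $X$ of the disk generated by $q$ lies in $N$. The analyticity in the next lemma is observed in \cite{Wr}.

\begin{lem}\label{L:rulings}
$QN$ is closed among nonzero differentials over $N$, and meets each stratum in a real analytic set. There are countably many rulings of $N$ which together contain the fiber of $QN$ over almost every point of $N$.
\end{lem}

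\begin{proof}
Fix $(X,q)$ with $X\in N$, and holomorphic equations for $N$ near $X$. Let $\Delta$ be a small connected neighbourhood of the identity in $\GLp$. By the identity theorem, a differential $q'$ near $q$ lies in $QN$ exactly when these equations vanish at $\pi(hq')$ for all $h\in\Delta$. This is a closed condition. Within a stratum it is a family of real analytic equations on a fixed open set, and locally finitely many of them suffice \cite{Fr}.

In each stratum, remove from $QN$ the points where it is an analytic manifold of top dimension. What remains is semianalytic of smaller dimension \cite{BiM}. Repeating this and taking connected components partitions $QN$ into countably many real analytic submanifolds. The construction is canonical, so these submanifolds inherit local $\GLp$ invariance from $QN$. By Sard's theorem, almost every $X\in N$ is a regular value of $\pi$ on all of them. The components of their sets of regular points are the required rulings.
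\end{proof}

\begin{lem}\label{L:closure}
Let $L$ be a ruling of $N$. Almost all points of $L$ have the same orbit closure $\cA_L$. Every nonempty open subset of $L$ is Zariski dense in $\cA_L$, and $N^{\Zar}=\overline{\pi(\cA_L)}$.
\end{lem}

\begin{proof}
Each of the countably many orbit closures meets $L$ in a real analytic subset, which is either null or all of $L$. So almost every point of $L$ has an orbit closure containing $L$, and any two such points have the same orbit closure. An open subset of $L$ contains an open piece of one of these orbits, and so is Zariski dense in $\cA_L$. The last claim follows because $\pi(L)$ is open in the connected manifold $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:linear}]
Let $q_0\in L$ have dense orbit in $\cA_L$, and apply Proposition \ref{P:transverse} to $E=T_{q_0}L$. For $h$ near the identity, $hE=T_{hq_0}L$. Since $D\pi$ is complex linear, it maps both $hE$ and $J_h$ onto the tangent space of $N$.

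The second alternative of the proposition would give $\dim\overline{\pi(\cA_L)}=d$, making $N$ algebraic. So the first holds, and $\dim J_h=d+1$. On the other hand $hE$ surjects onto the tangent space of $N$ with kernel containing $\bC\,h\omega_0$, so it has real dimension at least $2d+2$. Hence $hE=J_h$. By continuity, $hE$ is a complex subspace of dimension $d+1$ for every $h$ near the identity, including the identity itself.

Take $h(v)=v+\beta\bar v$ with $\beta$ small and nonzero. For $v\in E$, the complex space $hE$ contains both $v+\beta\bar v$ and $-ih(iv)=v-\beta\bar v$. Thus $E+\overline E\subset hE$, and comparing dimensions gives $E=\overline E$.

Such $q_0$ are dense, so every tangent space of $L$ is complex and defined over $\bR$. We finish with an observation attributed to Kontsevich, see \cite{Mo}. The Gauss map of the complex manifold $L$ is holomorphic and takes values in a real Grassmannian, so it is locally constant. Since $\omega$ lies in the tangent space at $\omega$, the manifold $L$ is locally linear.
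\end{proof}

\section{Proof of Theorem \ref{T:main}}\label{S:main}

Suppose $N$ has dimension $d$ and is $k$-ruled with $k\geq2$, and that $m=\dim N^{\Zar}>d$. Replacing $N$ by a connected open subset does not change $N^{\Zar}$. By Lemmas \ref{L:rulings} and \ref{L:closure} and Theorem \ref{T:linear}, we may therefore assume that $N$ is a small ball in the smooth locus of $N^{\Zar}$, with holomorphic sections $q_1,\ldots,q_k$ of $QN$ such that:
\begin{enumerate}
\item no two of the $q_i(X)$ are proportional, for any $X\in N$;
\item the differentials $tq_i(X)$, with $t$ in a small disk about 1, form a ruling $L_i$ contained in $\cA_i^\circ$, where $\cA_i=\cA_{L_i}$;
\item in period coordinates $L_i$ is open in a subspace $U_i\subset T_i$ of dimension $d+1$ defined over $\bR$.
\end{enumerate}
We write $T_i,H_i,R_i,F_i,K_i$ for the objects attached to $\cA_i$. The first three are constant along $N$. Let $\omega_i(X)$ be the square root of $q_i(X)$, and set $a_i(X)=p(\omega_i(X))\in H_i$.

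\begin{lem}\label{L:distinct}
If $i\neq j$, there is no symplectic isomorphism $\theta:H_i\to H_j$ such that $\theta a_i$ and $a_j$ are proportional on a nonempty open subset of $N$.
\end{lem}

\begin{proof}
Suppose $a_j=f\,\theta a_i$, where $f$ is holomorphic and nowhere zero. Then $\langle a_j,da_j\rangle=f^2\langle a_i,da_i\rangle$. By Lemma \ref{L:derivative}, $q_j$ and $f^2q_i$ have the same restriction to the tangent space of $N$. Both generate disks tangent to $N$, so they are equal by Lemma \ref{L:norm}. This contradicts (1).
\end{proof}

\begin{prop}\label{P:pair}
We have $m=d+1$, and $\cA_1$ and $\cA_2$ have the same rank $r$. Moreover:
\begin{enumerate}
\item $\dim K_i=\dim p(U_i)=r$ and $R_i\subset U_i$ for $i=1,2$;
\item there is a symplectic isomorphism $\theta:H_1\to H_2$ such that $\theta F_1=F_2$ along $N$ and $p(U_2)=\theta(p(U_1)^\perp)$;
\item $F_1$ is locally constant on the fibers of $\pi|_{\cA_1^\circ}$.
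\end{enumerate}
\end{prop}

\begin{proof}
Let $\Lambda=L_1\times_NL_2$, which has dimension $d+2$. Its Zariski closure $Z$ in $\cA_1^\circ\times\cA_2^\circ$ is irreducible, and dominates both factors by Lemma \ref{L:closure}. Let $c_i=\dim\cA_i-d-1$ be the codimension of $U_i$ in $T_i$. Since $Z$ lies in the fiber product over $\cM_{g,n}$,
\begin{equation}\label{E:dimZ}
\dim Z\leq\dim\cA_1+\dim\cA_2-m=c_1+c_2+2d+2-m.
\end{equation}

Consider the sum of the two relative cohomology bundles. Let $S$ be a connected finite \'etale cover of the smooth locus of $Z$ on which the Zariski closure $G$ of its monodromy is connected. Shrink $\Lambda$ and lift it to $S$, where it is still Zariski dense. The two tautological sections define a $G$ equivariant algebraic map
$$e:P\to T_1\oplus T_2,$$
which takes each fiber of $P$ onto a $G$ orbit. We first determine these orbits.

Under a dominant morphism of smooth connected varieties, the image of the fundamental group has finite index. So by Theorem \ref{T:orbit}, $G$ acts on $T_1\oplus T_2$ through a subgroup of $G(T_1)\times G(T_2)$ that surjects onto both factors. Let $G'$ be the image of this subgroup in $Sp(H_1)\times Sp(H_2)$, and let
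$$G_u\subset\Hom(H_1,R_1)\oplus\Hom(H_2,R_2)$$
be the kernel, which is a $G'$ invariant linear subspace. Complex symplectic Lie algebras are simple and have no outer automorphisms. By Goursat's lemma, either $G'$ is the whole product, or it is the graph of conjugation by a symplectic isomorphism $\theta:H_1\to H_2$. In both cases $G'$ is semisimple. Thus $G_u$ is the unipotent radical, and it surjects onto each $\Hom(H_i,R_i)$.

\emph{The product case.} The two summands have no irreducible constituent in common, so $G_u$ is their direct sum. Every fiber of $P$ then maps onto the open orbit
$$O=(T_1\setminus R_1)\times(T_2\setminus R_2).$$

\emph{The graph case.} By Schur's lemma, $\theta$ spans the space of flat sections of $\Hom(H_1,H_2)$ over $S$. This bundle is a real direct summand of a polarizable integral variation of Hodge structure of weight zero. By the theorem of the fixed part \cite[Theorem 7.22]{Sch}, the line $\bC\theta$ is a real Hodge structure of weight zero, so it has type $(0,0)$. Hence $\theta F_1=F_2$ on $S$. As $F_2$ is Lagrangian, the form
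$$b(x_1,x_2)=\langle\theta px_1,px_2\rangle$$
vanishes on the image of $e$. The locus in $S$ where $\theta p\omega_1$ and $p\omega_2$ are proportional is Zariski closed, and it is proper by Lemma \ref{L:distinct}. Remove it and shrink $\Lambda$ accordingly; this does not change $G$. We claim that every fiber of $P$ now maps onto
$$O=\{(x_1,x_2):b(x_1,x_2)=0,\text{ and }\theta px_1,px_2\text{ are independent}\},$$
which has codimension 1 in $T_1\oplus T_2$. We must check that $O$ is a single orbit. Identify $H_1$ with $H=H_2$ by $\theta$. By Witt's theorem, $Sp(H)$ is transitive on independent orthogonal pairs. By irreducibility of $H$, we have $G_u=\Hom(H,R_0)$ for a subspace $R_0\subset R_1\oplus R_2$ that surjects onto both summands. An element of $G_u$ can take arbitrary values in $R_0$ on the independent vectors $px_1$ and $px_2$. So $G_u$ is transitive on $(x_1+R_1)\times(x_2+R_2)$, and the claim follows.

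\smallskip
In either case, let $\kappa$ be the codimension in $O$ of the nonempty set $O\cap(U_1\oplus U_2)$. The algebraic set $e^{-1}(U_1\oplus U_2)$ contains $\sigma(\Lambda)$, and its fibers over $S$ have dimension $\dim G-\kappa$. Theorem \ref{T:AS} gives $d+2\leq\dim Z-\kappa$. With \eqref{E:dimZ}, this yields
$$1\leq m-d\leq c_1+c_2-\kappa.$$
In the product case $\kappa=c_1+c_2$. The same is true in the graph case if $b$ is not identically zero on $U_1\oplus U_2$. So we are in the graph case, $b$ vanishes on $U_1\oplus U_2$, and $\kappa=c_1+c_2-1$. It follows that $m=d+1$ and that \eqref{E:dimZ} is an equality.

Now $c_i=\dim\cA_i-m=\dim K_i\leq r$, so
$$\dim p(U_i)\geq2r-c_i\geq r.$$
Since $\theta p(U_1)$ and $p(U_2)$ are orthogonal, their dimensions sum to at most $2r$. All these inequalities are therefore equalities, which gives (1) and the formula for $p(U_2)$. The identity $\theta F_1=F_2$ extends to all of $N$ by analytic continuation, so (2) holds.

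Finally, at a general point of $S$ the kernel of the derivative of $S\to\cA_2^\circ$ embeds in $K_1$. By equality in \eqref{E:dimZ}, it is all of $K_1$. Since $F_1=\theta^{-1}F_2$, the derivative of $F_1$ vanishes in the directions of $K_1$ on an open subset of $\cA_1^\circ$, and hence everywhere. This is (3).
\end{proof}

We will twice use the following fact. If $F$ is Lagrangian in a symplectic space of dimension $2r$, and $U$ is any subspace of dimension $r$, then $F\cap U^\perp=(F+U)^\perp$, and so
\begin{equation}\label{E:perp}
\dim F\cap U^\perp=\dim F\cap U.
\end{equation}

\begin{proof}[Proof of Theorem \ref{T:main}]
Since $L_1\to N$ is a submersion with one dimensional fibers, $K_1\cap U_1=\bC\omega_1$. Proposition \ref{P:pair} gives $p(K_1)=F_1$ and $R_1\subset U_1$, so
\begin{equation}\label{E:line}
F_1\cap p(U_1)=p(K_1\cap U_1)=\bC a_1
\end{equation}
at every point of $N$. By \eqref{E:perp}, $F_1\cap p(U_1)^\perp$ is also a line.

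Now suppose $k=3$. Applying the proposition to the pairs $(1,2)$ and $(1,3)$ gives isomorphisms $\theta_2:H_1\to H_2$ and $\theta_3:H_1\to H_3$. Both $\theta_2^{-1}a_2$ and $\theta_3^{-1}a_3$ lie on this line. Thus $\theta_3\theta_2^{-1}a_2$ is proportional to $a_3$, contradicting Lemma \ref{L:distinct}. So triply ruled submanifolds are algebraic.

If $N$ is a closed, irreducible, triply ruled analytic subvariety, it follows that $N$ is an irreducible component of the preimage of $N^{\Zar}$. The smooth locus of $N^{\Zar}$ is connected, so the deck group permutes these components transitively. Each of them therefore maps onto $N^{\Zar}$.
\end{proof}

\section{Proof of Theorem \ref{T:finite}}

In this section definable means definable in the o-minimal structure $\bR_{\mathrm{an},\exp}$. We use two facts. First, every definable set is a finite union of connected definable real analytic submanifolds, called cells \cite{DM}. Second, each stratum is covered by finitely many simply connected definable open sets on which the period maps are definable. This holds because the flat and algebraic definable structures on the relative cohomology bundle agree \cite[Theorem 1.2]{BM}.

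\begin{proof}[Proof of Theorem \ref{T:finite}]
Fix a dimension $d$. Given $q$ in one of these finitely many open sets, and a complex subspace $U$ defined over $\bR$ that contains the period vector of $q$, let $L(q,U)$ be the germ at $q$ of the set of differentials with periods in $U$. Let $D\subset\cM_{g,n}$ be the set of $X$ for which there are three such germs $L(q_i,U_i)$ with the following properties:
\begin{enumerate}
\item the $q_i$ lie in $Q(X)$, and no two are proportional;
\item $\pi$ has constant rank $d$ on each germ;
\item the three image germs are equal.
\end{enumerate}
The $U_i$ range over real Grassmannians, and conditions on germs can be expressed by quantifying over the radii of balls. So $D$ is definable.

Each $L(q_i,U_i)$ is locally $\GLp$ invariant, so the common image is a triply ruled submanifold of dimension $d$. By Theorem \ref{T:main} and Lemma \ref{L:closure}, it lies in a $d$ dimensional variety of the form $\overline{\pi(\cA)}$. There are only countably many of these. Hence every cell of $D$ has real dimension at most $2d$.

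Now let $V\subset\cM_{g,n}$ be a triply ruled subvariety of dimension $d$. By Lemma \ref{L:rulings}, it has three rulings $L_i$ whose images overlap. After shrinking them, no element of one is proportional to an element of another. By Lemma \ref{L:closure}, $\overline{\pi(\cA_{L_i})}=V$, and $L_i\cap\cA_{L_i}^\circ$ is open and dense in $L_i$. So over each point in some nonempty open subset of the smooth locus of $V$, there are points $q_i\in L_i\cap\cA_{L_i}^\circ$ for $i=1,2,3$. Taking $U_i$ to be the tangent space of $\cA_{L_i}$ shows that this open subset lies in $D$.

It follows that $V$ contains a nonempty open subset of some cell of $D$ of real dimension $2d$. By analytic continuation $V$ contains the whole cell, and so $V$ is the Zariski closure of the cell. There are finitely many cells, and finitely many choices of $d$.
\end{proof}

\section{Proof of Theorem \ref{T:two}}\label{S:two}

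Let $B\subset\cT_{g,n}$ be a simply connected complex submanifold. A \emph{Prym family} over $B$ consists of a holomorphic family of double covers $Y_X\to X$, possibly branched or disconnected, together with a flat subspace $H\subset H^1(Y_X,\bC)^-$ of dimension $2r\geq4$ defined over $\bR$. We require that:
\begin{enumerate}
\item $F_X=H\cap H^{1,0}(Y_X)$ has dimension $r$ for all $X\in B$;
\item $\omega^2\in Q(X)$ for all $\omega\in F_X$;
\item the set of all $(Y_X\to X,\omega)$ with $0\neq\omega\in F_X$ is locally $\GLp$ invariant.
\end{enumerate}
For an $r$ dimensional subspace $U\subset H$ defined over $\bR$, set
$$N_U=\{X\in B:F_X\cap U\neq0\}.$$
This is the zero set of the determinant of $F_X\to H/U$. If it is neither empty nor all of $B$, we call it a \emph{determinantal hypersurface}.

The main point is that the orbit closures in Proposition \ref{P:pair} come from Prym families.

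\begin{lem}\label{L:prym}
Let $\cA$ have rank $r\geq2$. Suppose the fibers of $\pi|_{\cA^\circ}$ have dimension $r$, and that $F_q$ is locally constant on them. Let $q_0\in\cA^\circ$ lie over a smooth point of $\overline{\pi(\cA)}$. Then a neighbourhood $B$ of this point in $\overline{\pi(\cA)}$ carries a Prym family with $H=p(T)$. Taking square roots identifies a neighbourhood of $q_0$ in $\cA$ with an open subset of the total space of $F$ over $B$.
\end{lem}

\begin{proof}
Choose a small neighbourhood $\Omega$ of $q_0$ on which $\pi:\Omega\to B$ is isomorphic to the projection of a product of two balls. By hypothesis $F_q$ depends only on $X=\pi(q)$, and we write it as $F_X$. Fix $X\in B$. By Lemma \ref{L:derivative}, $a(q)=p\omega$ defines a local biholomorphism from the fiber $\Omega_X$ to $F_X$.

We first show that $q$ is a quadratic polynomial in $a(q)$. For $\mu\in T_XB$, let $\dot F(\mu):F_X\to H/F_X$ be the derivative of $F$. Define a homogeneous quadratic map $\psi:F_X\to T_X^*B$ by
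$$\psi(a)(\mu)=c^{-1}\langle a,\dot F(\mu)a\rangle.$$
Let $\rho:Q(X)\to T_X^*B$ be restriction. Lemma \ref{L:derivative}(1) says that $\rho(q)=\psi(a(q))$ on $\Omega_X$.

Let $C\subset Q(X)$ be the fiber over $X$ of the closure of $\cA$ in the cotangent bundle. It is a closed algebraic cone. By continuity, its nonzero elements generate disks that lie in $\overline{\pi(\cA)}$, and so are tangent to $B$. By Lemma \ref{L:norm}, $\rho|_C$ is injective and proper, so it is a homeomorphism onto a closed algebraic set. This set contains the image under $\psi$ of an open subset of $F_X$, and hence all of $\psi(F_X)$. The map
$$a\mapsto q_a=(\rho|_C)^{-1}\psi(a)$$
is continuous with algebraic graph, so it is holomorphic. Being homogeneous of degree 2, it is a quadratic polynomial.

Next we show that the double cover is constant on $\Omega_X$. Fix $q\in\Omega_X$, put $a=a(q)$, and let $a'\in F_X$ be independent of $a$. There are meromorphic functions $f_1,f_2$ on $X$ such that
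$$\phi_t:=q_{a+ta'}=(1+2tf_1+t^2f_2)\,q.$$
Suppose that $f_2\neq f_1^2$. Then the double cover $y^2=\phi_t(x)$ of $X\times\bP^1$ is an irreducible surface whose general fiber over $X$ is a smooth conic. The first cohomology of any smooth projective model is therefore pulled back from $X$, and so is fixed by the covering involution.

On the other hand, $\phi_t$ lies in a single stratum for $t$ in a Zariski open neighbourhood of 0. Over this set the double covers $(Y_t,\omega_t)$ form a smooth projective family, whose total space is birational to our surface. The covariant derivative of $p\omega_t$ with respect to $t$ equals $a'$ near $t=0$. It is thus a nonzero, globally defined, flat section of $H^1(Y_t,\bC)^-$. By the global invariant cycle theorem \cite[Th\'eor\`eme 4.1.1]{De}, it is the restriction of a class on a smooth compactification of the total space. This is a contradiction.

Hence $\phi_t=(1+tf_1)^2q$, and all elements of $\Omega_X$ have the same double cover $Y_X$. A holomorphic section of $\Omega\to B$ makes these covers into a holomorphic family. The square root of $q\in\Omega_X$, chosen continuously, is the holomorphic form on $Y_X$ with class $a(q)$. This identifies $\Omega$ with an open subset of the total space of $F$. The polynomial maps $a\mapsto q_a$ and $\omega\mapsto\omega^2$ agree on an open subset of $F_X$, hence everywhere, so (2) holds.

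It remains to check (3). Marking the branch points lifts $B$ to a submanifold $B'$ of some $\cT_{g,n'}$. Since $H$ is flat and defined over $\bR$, it suffices to show that $\omega^2\in QB'$ for all $X\in B$ and all nonzero $\omega\in F_X$. This is true on $\Omega$. The forms whose squares lie in the same stratum as $\Omega$ make up a connected dense open subset of the total space of $F$. By Lemma \ref{L:rulings}, the condition holds on this subset by analyticity, and then everywhere by closedness.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:two}(1)]
Let $N$ be doubly ruled and not algebraic, and shrink it as in Section \ref{S:main}. Proposition \ref{P:pair} gives $\dim N^{\Zar}=\dim N+1$. The $r$ dimensional space $U=p(U_1)$ contains $a_1$ and $\bar a_1$, so $r\geq2$. Thus Lemma \ref{L:prym} applies to $\cA_1$ at $q_1(X)$, for any $X\in N$.

Clearly $N\subset N_U$ near $X$. By \eqref{E:line}, which used only two rulings, $F_X\cap U=\bC a_1(X)$. So if $X'\in N_U$ is close to $X$, then $F_{X'}\cap U$ contains a vector close to $a_1(X)$. Its square is a point of $\cA_1$ close to $q_1(X)$, with periods in $T_1\cap p^{-1}(U)=U_1$. This point lies in $L_1$, and so $X'\in N$. Hence $N=N_U$ near $X$.

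Conversely, let $N_U$ be any determinantal hypersurface. By \eqref{E:perp}, $N_U=N_{U^\perp}$. At $X\in N_U$, choose nonzero $\omega\in F_X\cap U$ and $\omega'\in F_X\cap U^\perp$. Both $U$ and $U^\perp$ are defined over $\bR$, so the disks generated by $\omega^2$ and $\omega'^2$ stay in $N_U$ near $X$. These disks are distinct, because $\langle\omega',\bar\omega\rangle=0$ while $\langle\omega,\bar\omega\rangle\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:two}(2)]
Suppose $3g-3+n\geq3$ and $(g,n)\neq(1,3)$. If $g\geq2$, let $Y_X\to X$ be the disconnected double cover. Otherwise, let it be branched over four of the marked points if $g=1$, and over six if $g=0$. With $H=H^1(Y_X,\bC)^-$, this is a Prym family over all of $\cT_{g,n}$.

Choose $X_0$ whose image avoids the countably many proper subvarieties of the form $\overline{\pi(\cA)}$. Moving along the disk generated by a form in $F_{X_0}$, we find $X_1$ with $F_{X_1}\neq F_{X_0}$. Let $I_0\neq I_1$ be the corresponding complex structures on the real points of $H$. Some $I_0$ complex line is not $I_1$ invariant. Otherwise, as $r\geq2$, the map $I_1$ would be a scalar for $I_0$, hence equal to $-I_0$, which the Riemann bilinear relations forbid.

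The complexification of this real plane meets $F_{X_0}$ nontrivially and $F_{X_1}$ trivially. Adding general real vectors extends it to an $r$ dimensional $U$ with $X_0\in N_U$ and $X_1\notin N_U$. Let $N$ be an irreducible component of $N_U$ through $X_0$. It is a closed doubly ruled hypersurface. For any ruling $L$ of its smooth locus, Lemma \ref{L:closure} and the choice of $X_0$ give $\overline{\pi(\cA_L)}=\cM_{g,n}$. Since $N$ is closed, it contains the entire disk generated by a point of $L$ with dense orbit in $\cA_L$. So $N$ has dense image.

We now exclude the remaining cases. A doubly ruled submanifold has dimension at least 2, so it is open when $3g-3+n\leq2$. Suppose $\cT_{1,3}$ contains one that is not algebraic. Then $m=3$ and $\dim\cA_1=3+r\geq5$. In the Prym family given by Lemma \ref{L:prym}, $F_X$ contains a pencil, so its general member has a zero away from the marked points and branch points. Thus differentials in $\cA_1$ have an unmarked zero of even order.

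A stratum over $\cM_{1,3}$ with $u>0$ unmarked zeros has dimension $3+u$, and the orders of these zeros sum to at most 3. So $\cA_1$ must be a component of the five dimensional stratum with one double zero $z_1$, one simple zero $z_2$ and three poles. The only constraint on the zeros is that $2z_1+z_2$ be linearly equivalent to the divisor of marked points. Hence $z_2$ moves while $X$ is fixed. This contradicts the constancy of the double cover.
\end{proof}

\section{Proof of Theorem \ref{T:cone}}

Let $N$ have dimension $d\geq2$ and be a union of Teichm\"uller disks through $X_0$. Rulings of $N$ will mean rulings of its smooth locus.

\begin{lem}\label{L:cone}
$N$ is algebraic, and has a ruling $L$ with $\dim\cA_L=2d$.
\end{lem}

\begin{proof}
By Lemma \ref{L:rulings}, almost every point of $N$ has the form $\pi(hq)$, where $q\in Q(X_0)$ and $hq$ lies in one of countably many rulings. For a given $q$ and ruling $L$, the set of $h$ with $hq\in L$ is open. Using a countable dense subset of $\GLp$, we can therefore fix $h$ and $L$ so that the disks generated by
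$$C=Q(X_0)\cap h^{-1}L$$
cover a subset of $N$ of positive measure. The set $C$ is real analytic and locally invariant under complex scaling, so these disks depend on $\dim_\bR C-2$ real parameters. Hence $\dim_\bR C\geq2d$.

At a general point $q$ of a top dimensional piece of $C$, the tangent space to $C$ lies in $K_q$ for some local branch of $\cA_L$. By Lemma \ref{L:derivative}, the rank $r$ of $\cA_L$ is at least $d$. By the same lemma, the complex span of $T_qC$ and its conjugate has dimension at least $2d$. If $N$ were not algebraic, then by Theorem \ref{T:linear} this span would lie in a subspace of dimension $d+1$, contrary to $d\geq2$.

So $N$ is algebraic, and
$$d=\dim\overline{\pi(\cA_L)}\geq\dim\cA_L-r\geq r\geq d.$$
Equality holds throughout, which gives $\dim\cA_L=2d$.
\end{proof}

A dimension count of this kind is used to prove total geodesy in \cite[Section 5]{MMW}. We give an argument that allows $N$ to be singular.

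\begin{proof}[Proof of Theorem \ref{T:cone}]
As in the proof of Theorem \ref{T:main}, $N$ is a component of the preimage of $N^{\Zar}$ and maps onto $N^{\Zar}$. Choose a point of $L$ with dense orbit in $\cA_L$. Take the connected component through this point of the preimage of the smooth locus of $\cA_L$, and let $\widetilde\cA$ be its closure in the cotangent bundle of $\cT_{g,n}$. This is an irreducible, $\GLp$ invariant analytic variety of dimension $2d$.

By irreducibility, $\pi(\widetilde\cA)$ lies in one component of the preimage of $N^{\Zar}$. It contains an open subset of $N$, so this component is $N$. The map $\bP\widetilde\cA\to N$ is proper, hence surjective, and all its fibers have dimension at least $d-1$. So for every $X\in N$, the fiber of $\widetilde\cA$ over $X$ contains an irreducible algebraic cone of dimension $d$.

Teichm\"uller's theorem gives a homeomorphism from the open unit ball of $Q(X)$ to $\cT_{g,n}$. It carries the unit ball of this cone to a closed subset $N'\subset N$ that is a union of disks through $X$. The fundamental class of the cone shows that the Borel-Moore homology group $H_{2d}^{BM}(N')$ is nonzero. Consider the exact sequence
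$$0\to H_{2d}^{BM}(N')\to H_{2d}^{BM}(N)\to H_{2d}^{BM}(N\setminus N').$$
Since $N$ is irreducible, the middle group is generated by its fundamental class, and the last map is injective unless $N\setminus N'$ is empty. Therefore $N'=N$, and $X$ is joined to every other point of $N$ by a Teichm\"uller disk contained in $N$.
\end{proof}

\end{document}
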